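\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fI}{\mathcal I}
\newcommand{\Sg}{\mathbf{\Sigma}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\begin{document}
\title{A canonical obstruction to classification by countable structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a dichotomy for Borel equivalence relations that are Borel reducible to an action of an arbitrary Polish group. Such a relation $E$ is either classifiable by countable structures, or lies above a relation on a product of finite paths that contains a weighted $\ell_1$ relation and is contained in a $c_0$-equality. It follows that a single action decides classifiability: $E$ is classifiable by countable structures if and only if every Borel homomorphism from $\R^\N/\ell_1$ to $E$ maps a comeager set into one class. We also extend Greb\'ik's characterization by Property (IC) from tsi groups to all Polish groups. Finally, we show that a separable Banach space has a free action lying above $\E_0^\N$ if and only if it contains $c_0$, and we answer Greb\'ik's question on bounded topologies in the negative.
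\end{abstract}

\section{Introduction}

The subject of this paper is the line between those classification problems that can be solved by countable structures and those that cannot. In invariant descriptive set theory a classification problem is an equivalence relation on a Polish space, and problems are compared by \emph{Borel reducibility}. Many natural problems reduce to the orbit equivalence relation $E^X_G$ of an action of a Polish group $G$. A problem is \emph{classifiable by countable structures} if one can attach to each object, in a Borel way, a countable structure whose isomorphism type is a complete invariant.

Classification by real numbers has a single obstruction, the relation $\E_0$, by the theorem of Harrington, Kechris and Louveau \cite{HKL}. For countable structures the known obstruction is Hjorth's \emph{turbulence} \cite{HjBook}. Hjorth \cite{HjTurb} proved that a Borel relation $E^X_G$ fails to be classifiable exactly when some turbulent $G$-space embeds into $X$. This obstruction depends on $G$ and $X$, and Farah \cite{Farah} showed that the turbulent relations have no finite base under Borel reducibility.

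Greb\'ik \cite{Grebik} obtained more explicit results for \emph{tsi} Polish groups, that is, groups with a compatible two-sided invariant metric. He characterized classifiability by a combinatorial condition, Property (IC). He also found a base $\mathfrak B$ for non-classifiability, built from lsc submeasures and $c_0$-equalities. His proof depends on two-sided invariance, and he left the case of general Polish groups open. For classifiable actions of tsi groups he then extended the $\E_0^\N$-dichotomy of Hjorth and Kechris \cite{HK}, and asked whether a form of it survives without classifiability.

We settle both matters. First, we show that non-classifiability has one and the same cause for all Polish groups, namely the action of $\ell_1$ on $\R^\N$. Second, we show that the proposed extension of the $\E_0^\N$-dichotomy fails, and that no bound on Borel complexity can repair it.

\subsection{Overview of the results and arguments}

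Write $[L]=\{0,\dots,L\}$. A \emph{grid} is a space $Z=\prod_{n\in\N}[L_n]$ with all $L_n\ge1$. We say that an equivalence relation $E$ on a Polish space $Y$ \emph{contains a grid} if there are a grid $Z$ and a continuous map $\varphi:Z\to Y$ such that, for all $a,b\in Z$,
\begin{equation}\label{eq:sandwich}
\sum_{n}\frac{|a_n-b_n|}{2^n}<\infty
\quad\Longrightarrow\quad
(\varphi(a),\varphi(b))\in E
\quad\Longrightarrow\quad
\lim_{n\to\infty}\frac{|a_n-b_n|}{L_n}=0 .
\end{equation}
Let $\E_2$ and $E_{\ell_\infty}$ be the coset relations of $\ell_1$ and $\ell_\infty$ in $\R^\N$. A relation $R$ is \emph{generically $E$-ergodic} if every Baire measurable homomorphism from $R$ to $E$ maps a comeager set into a single class. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $E$ be a Borel equivalence relation on a Polish space. Suppose that $E$ is Borel reducible to the orbit equivalence relation, Borel or not, of a Borel action of a Polish group. Then exactly one of the following holds:
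\begin{enumerate}
\item $E$ is classifiable by countable structures,
\item $E$ contains a grid.
\end{enumerate}
Moreover, (1) holds if and only if $\E_2$ is generically $E$-ergodic.
\end{theorem}

Thus the Borel equivalence relations lying between the two outer relations in \eqref{eq:sandwich} form a base for non-classifiability. This base is a subclass of $\mathfrak B$, and it works for all Polish groups at once. The theorem also shows that a failure of classifiability is always witnessed on a compact set. Our proof is classical and does not use \cite{HjTurb}.

Property (IC) says roughly that, at every scale, the space splits into countably many Borel pieces inside which sufficiently small steps never add up to a large displacement; see Definition~\ref{def:IC}. The next result removes the tsi hypothesis from \cite[Theorem~1.3]{Grebik}.

\begin{theorem}\label{thm:IC}
Let $G$ be any Polish group and $X$ a Polish $G$-space such that $E^X_G$ is Borel. Then $E^X_G$ is classifiable by countable structures if and only if it satisfies Property (IC).
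\end{theorem}

There are three ingredients. When (IC) fails, we build a map from a grid by the method of Miller's proof of the $\mathbb G_0$-dichotomy \cite{KST,Miller}. At each stage only finitely many conjugations matter, and we choose the length of the steps after they are nearly fixed. This makes the steps small at every point of the grid. Next, infinite products of these steps need not converge in $G$. We therefore move both of the given points, in alternation, towards a common limit. This is in the spirit of the games of Lupini and Panagiotopoulos \cite{LP}. Finally, when (IC) holds, we classify an orbit by the intersection pattern of certain open subsets of $G$. These are a variant of the local orbits in Hjorth's Scott analysis \cite{HjBook}. The proof that the invariant is complete follows Vaught's proof of the Lopez-Escobar theorem \cite{Vaught}.

Grids also govern generic ergodicity for targets that do not come from group actions. Kanovei and Reeken \cite{KR} and Larson and Zapletal \cite{LZ} found large classes of relations $F$ such that all turbulent actions are generically $F$-ergodic. It is enough to check one action.

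\begin{theorem}\label{thm:transfer}
The following are equivalent for an analytic equivalence relation $F$ on a Polish space:
\begin{enumerate}
\item the orbit equivalence relation of every turbulent action is generically $F$-ergodic,
\item $\E_2$ is generically $F$-ergodic,
\item $E_{\ell_\infty}$ is generically $F$-ergodic,
\item $F$ contains no grid.
\end{enumerate}
\end{theorem}

We turn to $\E_0^\N$. A Polish topology that makes an action continuous is \emph{bounded} if for every $x$ there is a neighborhood $\Delta$ of $1_G$ with $\overline{\Delta\cdot x}\subseteq G\cdot x$. Greb\'ik proved that a bounded topology rules out $\E_0^\N\le_B E^X_G$, and that the converse holds for classifiable Borel relations induced by tsi groups. He asked whether the converse holds for all Borel relations induced by tsi groups \cite[Question~8.1(2)]{Grebik}.

\begin{theorem}\label{thm:E3}
\begin{enumerate}
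\item A separable Banach space has a free Borel action whose orbit equivalence relation lies above $\E_0^\N$ if and only if it contains an isomorphic copy of $c_0$.
\item For every $\alpha<\omega_1$ there is a free continuous action of $\ell_1$ on $\R^\N$ such that, in every Polish topology with the same Borel sets, some orbit is not $\Sg^0_\alpha$.
\end{enumerate}
In particular, there are Borel orbit equivalence relations of $\ell_1$, of arbitrarily high potential complexity, that admit no bounded topology and do not lie above $\E_0^\N$.
\end{theorem}

\section{Preliminaries}

Our reference for descriptive set theory is \cite{Kechris}. We often use the Kuratowski--Ulam theorem and the fact that the category quantifiers $\exists^*,\forall^*$ preserve Borel sets \cite[8.41, 16.1]{Kechris}. For a finite sequence $s$, we write $N_s$ for the set of infinite sequences extending $s$ in the product space at hand.

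\subsection{Polish $G$-spaces}

A \emph{Polish $G$-space} is a Polish space $X$ with a continuous action of a Polish group $G$. Every Borel action on a standard Borel space is of this form for a suitable topology \cite[5.2.1]{BK}.

Fix a compatible right-invariant metric $d$ on $G$. Put $\|g\|=d(g,1_G)$ and $\Delta_\epsilon=\{g:\|g\|<\epsilon\}$. Then $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$, and the open $\epsilon$-ball around $g$ is $\Delta_\epsilon g$. The metric $d$ need not be complete, but $D(g,h)=d(g,h)+d(g^{-1},h^{-1})$ is a complete compatible metric.

For $x,y\in X$ let
\[
\rho(x,y)=\inf\{\|g\|:g\cdot x=y\},
\]
where $\inf\emptyset=\infty$. This function is symmetric and satisfies the triangle inequality, and $\rho(g\cdot x,h\cdot x)\le d(g,h)$. A \emph{$\delta$-chain} is a sequence $x_0,\dots,x_l$ with $\rho(x_i,x_{i+1})<\delta$ for all $i<l$. If $E^X_G$ is Borel, then the sets $\{\rho<\epsilon\}$ are Borel \cite[7.1.2]{BK}.

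For $B\subseteq X$ let $G(x,B)=\{g:g\cdot x\in B\}$. Note that $G(h\cdot x,B)=G(x,B)h^{-1}$.

\subsection{Borel reducibility and turbulence}

A \emph{homomorphism} from $E$ to $F$ is a map that sends $E$-related points to $F$-related points. A \emph{reduction} also sends unrelated points to unrelated points. We write $E\le_B F$, and say that $F$ lies above $E$, if there is a Borel reduction. A relation is classifiable by countable structures if it is Borel reducible to isomorphism of structures with universe $\N$ in a countable language. The relation $\E_0$ is eventual equality on $2^\N$. Two elements of $2^{\N\times\N}$ are $\E_0^\N$-related if their $k$-th rows are $\E_0$-related for every $k$.

Let $U\ni x$ be open and let $V$ be a symmetric open neighborhood of $1_G$. The \emph{local orbit} $\mathcal O(x,U,V)$ consists of the last terms of the sequences $x=x_0,\dots,x_l$ in $U$ with $x_{i+1}\in V\cdot x_i$. An action is \emph{turbulent} if all orbits are dense and meager and all local orbits are somewhere dense.

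\begin{theorem}[Hjorth {\cite[Chapter 3]{HjBook}}]\label{thm:hjorth}
The action of $\ell_1$ on $\R^\N$ by translation is turbulent. The orbit equivalence relation of a turbulent action is generically $E$-ergodic whenever $E$ is classifiable by countable structures.
\end{theorem}

\subsection{Grids}

For a grid $Z=\prod_m[L_m]$ let $T_n=\prod_{m<n}[L_m]$. Let $E^{\ell_1}_Z$ and $E^{c_0}_Z$ be the equivalence relations on $Z$ defined by the first and the last condition in \eqref{eq:sandwich}. An \emph{$m$-edge} of $Z$, or of $T_n$ with $n>m$, is a pair $(a,b)$ such that $b_m=a_m+1$ and $a,b$ agree at all other coordinates. A map $\varphi$ from $Z$ to a Polish $G$-space is \emph{short} if $\rho(\varphi(a),\varphi(b))\le2^{-m}$ for every $m$ and every $m$-edge $(a,b)$.

\section{Maps defined on grids}

We start with the lemma that replaces completeness of an invariant metric.

\begin{lemma}\label{lm:short}
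Let $X$ be a Polish $G$-space. Every continuous short map $\varphi:Z\to X$ is a homomorphism from $E^{\ell_1}_Z$ to $E^X_G$.
\end{lemma}

\begin{proof}
Let $(a,b)\in E^{\ell_1}_Z$. Then $t(n)=2^{-n}+\sum_{m\ge n}2^{-m}|a_m-b_m|$ tends to $0$. We construct integers $0=n_0<n_1<\dots$, points $c^j\in Z$ and elements $p_j\in G$. Start with $c^0=a$, $c^1=b$ and $p_0=p_1=1_G$.

Let $c^{j+2}$ be obtained from $c^j$ by changing the values on $[n_j,n_{j+1})$. For even $j$ we change them from those of $a$ to those of $b$, and for odd $j$ from those of $b$ to those of $a$. Since $\varphi$ is short, there is $g_j$ with $\|g_j\|<t(n_j)$ and $g_j\cdot\varphi(c^j)=\varphi(c^{j+2})$. Put $p_{j+2}=g_jp_j$.

The element $p_j$ is available as soon as $n_0,\dots,n_{j-1}$ are chosen. So for $j\ge1$ we can take $n_j$ so large that $D(gp_j,p_j)<2^{-j}$ whenever $\|g\|<t(n_j)$. Then $(p_{2j})_j$ and $(p_{2j+1})_j$ are $D$-Cauchy. Let $p$ and $q$ be their limits.

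Both $(c^{2j})_j$ and $(c^{2j+1})_j$ converge to the point $c$ that agrees with $b$ on the even intervals and with $a$ on the odd ones. We have $p_{2j}\cdot\varphi(a)=\varphi(c^{2j})$ and $p_{2j+1}\cdot\varphi(b)=\varphi(c^{2j+1})$. By continuity, $p\cdot\varphi(a)=\varphi(c)=q\cdot\varphi(b)$.
\end{proof}

The next lemma turns meagerness into the second implication of \eqref{eq:sandwich}. Its first step is the standard description of meager subsets of products of finite sets, as in \cite{Talagrand}.

\begin{lemma}\label{lm:meager}
Let $F$ be an equivalence relation on a grid $Z$ that is meager in $Z^2$ and contains $E^{\ell_1}_Z$. Then $F$ contains a grid.
\end{lemma}

\begin{proof}
Cover $F$ by an increasing sequence of closed nowhere dense sets $F_j$. We choose consecutive nonempty finite intervals $I_0,I_1,\dots$ covering $\N$, and $u_j,v_j\in\prod_{m\in I_j}[L_m]$, such that
\[
a\rest I_j=u_j\ \wedge\ b\rest I_j=v_j\quad\Longrightarrow\quad(a,b)\notin F_j .
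\]
To find $I_j,u_j,v_j$, go through the finitely many pairs of sequences of length $\min I_j$. For each of them, extend the pair of continuations obtained so far so as to avoid $F_j$.

Group the intervals into consecutive blocks, with $n+1$ intervals in the $n$-th block. Let $J_n$ be the union of this block, so that $\min J_n\ge n$. A \emph{move} changes at most one coordinate, and by at most $1$. Choose $K_n\ge1$ such that, for each $I_j\subseteq J_n$, one can pass from $u_j$ to $v_j$ in exactly $K_n$ moves. Put $L'_n=(n+1)K_n$. Let $\gamma_n:[L'_n]\to\prod_{m\in J_n}[L_m]$ be the path that starts with $u_j$ on every $I_j\subseteq J_n$ and performs these moves, one interval after another. On $Z'=\prod_n[L_n']$ define a continuous map $\psi:Z'\to Z$ by $\psi(a)\rest J_n=\gamma_n(a_n)$.

Since $\min J_n\ge n$, we have
\[
\sum_m2^{-m}|\psi(a)_m-\psi(b)_m|\le\sum_n2^{-n}|a_n-b_n|.
\]
So $\psi$ is a homomorphism from $E^{\ell_1}_{Z'}$ to $F$.

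Suppose that $(a,b)\notin E^{c_0}_{Z'}$. As $K_n/L'_n\to0$, we may assume by symmetry that $b_n\ge a_n+2K_n$ for infinitely many $n$. For each such $n$, all the moves in some $I_j\subseteq J_n$ take place between times $a_n$ and $b_n$. Then $\psi(a)\rest I_j=u_j$ and $\psi(b)\rest I_j=v_j$. Hence $(\psi(a),\psi(b))$ lies outside infinitely many $F_j$, and therefore outside $F$.
\end{proof}

\begin{lemma}\label{lm:obstruction}
If $E$ contains a grid, then neither $E_{\ell_\infty}$ nor $\E_2$ is generically $E$-ergodic. In particular, $E$ is not classifiable by countable structures.
\end{lemma}

\begin{proof}
Let $\varphi$ satisfy \eqref{eq:sandwich}. Define a Borel map $\theta:\R^\N\to Z$ by letting $\theta(x)_n$ be the distance from $\lfloor x_n\rfloor$ to $2L_n\mathbb Z$. Then $|\theta(x)_n-\theta(y)_n|\le|x_n-y_n|+1$. So $\varphi\circ\theta$ is a homomorphism from $E_{\ell_\infty}$, and hence from $\E_2$, to $E$.

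The preimage of an $E$-class is contained in $\{x:(\theta(x),a)\in E^{c_0}_Z\}$ for some $a\in Z$. This set is meager. Indeed, for each $n$ there is a nonempty open set of values of $x_n$ for which $|\theta(x)_n-a_n|\ge L_n/2$. The last assertion follows from Theorem~\ref{thm:hjorth}.
\end{proof}

\section{Property (IC)}

Throughout this section $X$ is a Polish $G$-space. We need Property (IC) relative to a given notion of a large displacement.

\begin{definition}\label{def:IC}
Let $S\subseteq X^2$. A set $B\subseteq X$ is \emph{$(S,\delta)$-independent} if there is no $\delta$-chain $x_0,\dots,x_l$ in $B$ with $(x_0,x_l)\in S$. Let $\fI_S$ be the $\sigma$-ideal generated by the Borel sets that are $(S,\delta)$-independent for some $\delta>0$. The relation $E^X_G$ satisfies \emph{Property (IC)} if $X\in\fI_{\{\rho\ge\epsilon\}}$ for every $\epsilon>0$.
\end{definition}

This agrees with \cite[Definition~1.1]{Grebik}. When $E^X_G$ is not Borel, the set $\{\rho\ge\epsilon\}$ need not be analytic, so we use approximations to it. For $1\le\alpha<\omega_1$ and $\epsilon>0$, let $S_{\alpha,\epsilon}$ be the set of pairs $(x,y)$ for which there is a $\Sg^0_\alpha$ set $B\subseteq X$ such that
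\[
G(x,B)\text{ is meager in }\Delta_{2\epsilon}\quad\text{and}\quad G(y,B)\text{ is nonmeager in }\Delta_\epsilon .
\]
Using a universal $\Sg^0_\alpha$ set, we see that $S_{\alpha,\epsilon}$ is analytic. If $\|h\|<\epsilon$, then $\Delta_\epsilon h\subseteq\Delta_{2\epsilon}$, so $(x,h\cdot x)\notin S_{\alpha,\epsilon}$. Hence $S_{\alpha,\epsilon}\subseteq\{\rho\ge\epsilon\}$.

We first show that a decomposition into independent sets yields invariants.

\begin{theorem}\label{thm:classify}
Let $1\le\alpha<\omega_1$. Let $A\subseteq X$ be an invariant set such that $A\in\fI_{S_{\alpha,\epsilon}}$ for every $\epsilon>0$. Then there is a Borel assignment $x\mapsto M_x$ of countable structures to the points of $X$ such that
\begin{enumerate}
\item[(a)] if $(x,y)\in E^X_G$, then $M_x\cong M_y$,
\item[(b)] if $x,y\in A$ and $M_x\cong M_y$, then $x$ and $y$ belong to the same invariant $\Sg^0_\alpha$ sets.
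\end{enumerate}
\end{theorem}

\begin{proof}
For each $k$, cover $A$ by Borel sets $B_{k,l}$, $l\in\N$, where $B_{k,l}$ is $(S_{\alpha,2^{-k}},\delta_{k,l})$-independent and $\delta_{k,l}>0$ is rational. Let $\mathcal A$ be the countable Boolean algebra generated by these sets and a countable base of $X$. There are three steps.

\medskip\noindent{\bf (I)} \emph{The structures.}
For $x\in X$ and $P\in\mathcal A$, let $O_x(P)$ be the largest open subset of $G$ in which $G(x,P)$ is comeager. Call $g\in G$ \emph{typical} for $x$ if
\[
g\in O_x(P)\iff g\cdot x\in P\qquad\text{for all }P\in\mathcal A .
\]
The typical elements are comeager, since Borel sets have the Baire property.

A \emph{label} is a pair $(P,\delta)$ with $P\in\mathcal A$ and $\delta>0$ rational. Say that two elements of $O_x(P)$ are \emph{$\delta$-connected} if they are joined by a finite sequence in $O_x(P)$ whose consecutive terms have $d$-distance less than $\delta$. The intermediate terms can be taken from any prescribed dense subset of $G$. The classes of this equivalence relation are open, so there are countably many of them. We call them the \emph{cells} of $x$ with label $(P,\delta)$. Cells with different labels are regarded as different objects.

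Let $M_x$ be the structure whose elements are the cells of $x$. It has a unary predicate for each label, and a binary predicate that holds of $C,C'$ when $C\cap C'\ne\emptyset$. It is infinite, because each label $(X,\delta)$ is used. Right multiplication by $h^{-1}$ is a $d$-isometry that maps $O_x(P)$ onto $O_{h\cdot x}(P)$. This gives (a).

Fix a countable dense set $\Gamma\subseteq G$. For $\gamma\in\Gamma$ the condition $\gamma\in O_x(P)$ is Borel in $x$. Every cell is represented by its label together with an element of $\Gamma$. Equality and intersection of cells can be tested with finite sequences from $\Gamma$, so they are Borel conditions on $x$ and the representatives. Enumerating the cells by their least representatives makes $x\mapsto M_x$ a Borel map.

Let $C$ have label $(P,\delta)$. A \emph{subcell} of $C$ is a cell $C'$ that meets $C$ and has a label $(P',\delta')$ with $P'\subseteq P$ and $\delta'\le\delta$. In this case $C'\subseteq C$. Isomorphisms preserve the subcell relation.

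\medskip\noindent{\bf (II)} \emph{Let $x\in A$, let $C$ be a cell of $x$, and let $B$ be $\Sg^0_\alpha$. If $G(x,B)$ is not comeager in $C$, then it is meager in some subcell of $C$.}

Let $(P,\delta)$ be the label of $C$. There are a typical $g_0\in C$ and $\epsilon=2^{-k}$ such that $G(x,B)$ is meager in $\Delta_{2\epsilon}g_0$. Equivalently, $G(g_0\cdot x,B)$ is meager in $\Delta_{2\epsilon}$. Since $A$ is invariant, $g_0\cdot x\in B_{k,l}$ for some $l$. Put $P'=P\cap B_{k,l}$ and $\delta'=\min\{\delta,\delta_{k,l}\}$. As $g_0$ is typical, it lies in a cell $C'$ with label $(P',\delta')$, and $C'$ is a subcell of $C$.

Let $g\in C'$ be typical. Then $g_0$ and $g$ are $\delta'$-connected through typical elements of $O_x(P')$. Applying these elements to $x$, we get a $\delta'$-chain in $B_{k,l}$ from $g_0\cdot x$ to $g\cdot x$. Therefore $(g_0\cdot x,g\cdot x)\notin S_{\alpha,\epsilon}$. It follows that $G(g\cdot x,B)$ is meager in $\Delta_\epsilon$, that is, $G(x,B)$ is meager in $\Delta_\epsilon g$. These balls cover $C'$, because the typical elements are dense. So $G(x,B)$ is meager in $C'$.

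\medskip\noindent{\bf (III)} \emph{Let $x,y\in A$ and let $\iota:M_x\to M_y$ be an isomorphism. If $1\le\beta\le\alpha$, $B$ is $\Sg^0_\beta$ and $C$ is a cell of $x$, then $G(x,B)$ is meager in $C$ if and only if $G(y,B)$ is meager in $\iota(C)$.}

We argue by induction on $\beta$. Let $B$ be open, and suppose that $G(x,B)$ is nonmeager in a cell $C$ with label $(P,\delta)$. Pick a typical $g\in C$ with $g\cdot x\in B$, and a basic open set $U$ with $g\cdot x\in U\subseteq B$. Then $g$ lies in a subcell $C'$ of $C$ with label $(P\cap U,\delta)$. The cell $\iota(C')\subseteq\iota(C)$ has the same label, so $G(y,B)$ is comeager in it. The converse is symmetric.

If $\beta>1$, write $B=\bigcup_n(X\setminus B_n)$, where $B_n$ is $\Sg^0_{\beta_n}$ and $\beta_n<\beta$. By (II), the set $G(x,B)$ is nonmeager in $C$ if and only if some $G(x,B_n)$ is meager in some subcell of $C$. The same holds for $y$ and $\iota(C)$, so the induction hypothesis applies.

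\medskip
If $B$ is invariant, then $G(x,B)$ is $G$ or $\emptyset$ according to whether $x\in B$. Thus (III) implies (b).
\end{proof}

We now show that the absence of a decomposition yields a map from a grid.

\begin{theorem}\label{thm:build}
Let $\epsilon>0$ and let $S\subseteq\{\rho\ge\epsilon\}$ be analytic. Let $P$ be a Polish space and $\pi:P\to X$ a continuous map with $\pi(P)\notin\fI_S$. Then there are a grid $Z$ and a continuous map $\varphi:Z\to P$ such that $\pi\circ\varphi$ is short and the preimage of every orbit under $\pi\circ\varphi$ is meager.
\end{theorem}

\begin{proof}
Call a set \emph{null} if it is a Borel member of $\fI_S$. Being $(S,\delta)$-independent is a $\mathbf\Pi^1_1$ on $\Sg^1_1$ property. By the first reflection theorem \cite[35.10]{Kechris}, every analytic $(S,\delta)$-independent set is contained in a Borel one, and so in a null set.

The set $S$ is nonempty, since $X\notin\fI_S$. Fix a Polish space $Q$ and a continuous map $\sigma:Q\to X^2$ with range $S$. Fix complete metrics on $P$ and $Q$, and use the metric $D$ on $G$. Let $(t_n)_n$ list $\N^{<\N}$, with every sequence repeated infinitely often. We will choose $L_n$ and $s_n\in T_n$ recursively.

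\medskip\noindent{\bf (I)} \emph{Configurations.}
Suppose that $L_m$ and $s_m$ are defined for $m<n$. A \emph{mark} of $T_n$ is a pair of elements of $T_n$ of the form $(s_m\cat0\cat r,\ s_m\cat L_m\cat r)$ with $m<n$. An \emph{$n$-configuration} $\kappa$ consists of the following entries:
\begin{itemize}
\item a point $p_s\in P$ for each $s\in T_n$, for which we write $x_s=\pi(p_s)$,
\item an element $g_{s,t}\in G$ for each $m$-edge $(s,t)$ of $T_n$, with $\|g_{s,t}\|\le2^{-m}$ and $g_{s,t}\cdot x_s=x_t$,
\item a point $q_{s,t}\in Q$ for each mark $(s,t)$ of $T_n$, with $\sigma(q_{s,t})=(x_s,x_t)$.
\end{itemize}
The $n$-configurations form a closed subset of a finite product of Polish spaces. Fixing the last coordinate of an $(n+1)$-configuration gives an $n$-configuration, which we call a \emph{slice}.

A configuration \emph{avoids} $N\subseteq X$ if none of its points $x_s$ is in $N$. A set $K$ of $n$-configurations is \emph{large} if every null set is avoided by some member of $K$. If a countable union is large, then so is one of its terms.

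\medskip\noindent{\bf (II)} \emph{The recursion.}
We construct large Borel sets $K_n$ of $n$-configurations such that
\begin{itemize}
\item all slices of members of $K_{n+1}$ belong to $K_n$,
\item as $\kappa$ ranges over $K_{n+1}$, each entry ranges over a set of diameter at most $2^{-n}$.
\end{itemize}
The set $K_0=P$ is large by assumption. Given $K_n$, choose $s_n\in T_n$, extending $t_n$ if this is possible.

For each $s\in T_n$, fix a path from $s_n$ to $s$ along edges of $T_n$, traversed in either direction. Multiplying the group entries along this path, or their inverses, gives a continuous function $\kappa\mapsto u_s(\kappa)\in G$ with $u_s(\kappa)\cdot x_{s_n}(\kappa)=x_s(\kappa)$. By continuity, every $n$-configuration has an open neighborhood $O$ for which there is $\delta>0$ with
\begin{equation}\label{eq:conj}
\|u_s(\kappa')\,w\,u_s(\kappa)^{-1}\|<2^{-n}\qquad\text{for all }\kappa,\kappa'\in O,\ w\in\Delta_\delta,\ s\in T_n .
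\end{equation}
Countably many such neighborhoods cover $K_n$. So we can fix $O$ and $\delta$ such that $K_n\cap O$ is large.

Let $N$ be null, and consider the analytic set
\[
\{x_{s_n}(\kappa):\kappa\in K_n\cap O\text{ and }\kappa\text{ avoids }N\}.
\]
It is not $(S,\delta)$-independent. Otherwise it would be contained in a null set $N'$, and no member of $K_n\cap O$ would avoid $N\cup N'$. Hence there are $\kappa^0,\dots,\kappa^L\in K_n\cap O$ avoiding $N$, and $w_0,\dots,w_{L-1}\in\Delta_\delta$, such that
\[
w_i\cdot x_{s_n}(\kappa^i)=x_{s_n}(\kappa^{i+1})\quad\text{and}\quad(x_{s_n}(\kappa^0),x_{s_n}(\kappa^L))\in S .
\]
Here $L\ge1$, as $S$ is irreflexive. With $L_n=L$, the $\kappa^i$ are the slices of an $(n+1)$-configuration. Indeed, by \eqref{eq:conj} we can assign $u_s(\kappa^{i+1})w_iu_s(\kappa^i)^{-1}$ to the new edge $(s\cat i,s\cat(i+1))$. To the single new mark $(s_n\cat0,s_n\cat L)$ we assign a $\sigma$-preimage of the displayed element of $S$.

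A countable union of null sets is null, so one value of $L$ works for all $N$. Let $L_n$ be such a value. Then the Borel set of $(n+1)$-configurations with all slices in $K_n$ is large. Cover it by countably many open sets in which every entry varies by at most $2^{-n}$. Let $K_{n+1}$ be a large piece.

\medskip\noindent{\bf (III)} \emph{The limit.}
Let $Z=\prod_n[L_n]$ and pick $\kappa_n\in K_n$ for every $n$. By the two properties of the sets $K_n$, the maps $a\mapsto p_{a\rest n}(\kappa_n)$ converge uniformly to a continuous map $\varphi:Z\to P$. Write $\phi=\pi\circ\varphi$.

Let $(a,b)$ be an $m$-edge of $Z$. For the same reason, the entries $g_{a\rest n,b\rest n}(\kappa_n)$ converge to some $g\in G$. Then $\|g\|\le2^{-m}$ and $g\cdot\phi(a)=\phi(b)$, so $\phi$ is short. Passing to the limit in the entries from $Q$, we likewise obtain
\begin{equation}\label{eq:marks}
\bigl(\phi(s_m\cat0\cat c),\ \phi(s_m\cat L_m\cat c)\bigr)\in S\qquad\text{for all }m\text{ and all }c\in\textstyle\prod_{n>m}[L_n].
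\end{equation}

Suppose that $\phi^{-1}(G\cdot x)$ is nonmeager. Countably many sets of the form $\Delta_{\epsilon/2}g\cdot x$ cover $G\cdot x$. The preimage of one of them is analytic and nonmeager, so it is comeager in some $N_t$ with $t\in\bigcup_nT_n$. Choose $m$ such that $s_m$ extends $t$. For some $c$, this preimage contains both $s_m\cat0\cat c$ and $s_m\cat L_m\cat c$. Their images are at $\rho$-distance less than $\epsilon$, which contradicts \eqref{eq:marks}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:IC}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lm:obstruction}, the alternatives are mutually exclusive. Once we know that one of them holds, the last assertion follows from Theorem~\ref{thm:hjorth} and Lemma~\ref{lm:obstruction}.

Let $Y$ be the underlying space of $E$. Let $f:Y\to X$ be a Borel reduction from $E$ to $E^X_G$, where $X$ is a Polish $G$-space. Refine the topology of $Y$ so that $f$ is continuous. This is harmless, since a map that is continuous for the finer topology on its target is continuous for the original one. Put $P=G\times Y$, $\pi(g,y)=g\cdot f(y)$ and $A=\pi(P)$. The set $A$ is invariant.

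The set
\[
R=\{(g\cdot f(y),h\cdot f(z)):g,h\in G,\ (y,z)\notin E\}
\]
is analytic and disjoint from $E^X_G$. By Lusin's separation theorem there is a Borel set $W_0\supseteq E^X_G$ disjoint from $R$. Both $R$ and $E^X_G$ are $G\times G$-invariant. So they are also separated by the invariant Borel set
\[
W=\{(x,x'):\forall^*(g,h)\ (g\cdot x,h\cdot x')\in W_0\}.
\]
Fix $\alpha$ such that $W$ is $\Sg^0_\alpha$.

Suppose first that $A\in\fI_{S_{\alpha,\epsilon}}$ for every $\epsilon>0$. Let $x\mapsto M_x$ be given by Theorem~\ref{thm:classify}. If $(y,z)\in E$, then $M_{f(y)}\cong M_{f(z)}$ by (a). If $(y,z)\notin E$, then the section of $W$ at $f(y)$ is an invariant $\Sg^0_\alpha$ set that contains $f(y)$ but not $f(z)$. So $M_{f(y)}\not\cong M_{f(z)}$ by (b). Thus $E$ is classifiable by countable structures.

Suppose next that $A\notin\fI_{S_{\alpha,\epsilon}}$ for some $\epsilon$. Let $\varphi:Z\to G\times Y$ be given by Theorem~\ref{thm:build}, and let $\varphi_Y$ be its second coordinate. The pullback $F$ of $E$ under $\varphi_Y$ is Borel, and it equals the pullback of $E^X_G$ under $\pi\circ\varphi$. It contains $E^{\ell_1}_Z$ by Lemma~\ref{lm:short}. Its classes are meager, so $F$ is meager by the Kuratowski--Ulam theorem. By Lemma~\ref{lm:meager}, $F$ contains a grid. Composing with $\varphi_Y$ shows that $E$ does as well.
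\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:IC}]
Assume Property (IC), and fix $\alpha$ such that $E^X_G$ is $\Sg^0_\alpha$. Since $S_{\alpha,\epsilon}\subseteq\{\rho\ge\epsilon\}$, Theorem~\ref{thm:classify} applies with $A=X$. Every orbit is an invariant $\Sg^0_\alpha$ set, so $x\mapsto M_x$ is a reduction.

If Property (IC) fails at $\epsilon$, apply Theorem~\ref{thm:build} to the Borel set $S=\{\rho\ge\epsilon\}$ and the identity map of $X$. As in the previous proof, $E^X_G$ contains a grid. By Lemma~\ref{lm:obstruction} it is not classifiable by countable structures.
\end{proof}

\section{Proof of Theorem \ref{thm:transfer}}

The implication (1)$\Rightarrow$(2) holds because $\E_2$ comes from a turbulent action. We have (2)$\Rightarrow$(3) because $\E_2\subseteq E_{\ell_\infty}$, and (3)$\Rightarrow$(4) by Lemma~\ref{lm:obstruction}. We prove that the failure of (1) implies the failure of (4).

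Let $X$ be a turbulent $G$-space. Let $f$ be a Baire measurable homomorphism from $E^X_G$ to $F$ under which no class has a comeager preimage. Fix dense open sets $C_n\subseteq X$ such that $f$ is continuous on $C=\bigcap_nC_n$. The preimage of an $F$-class is invariant and has the Baire property. Since orbits are dense, it is meager \cite[8.46]{Kechris}. Hence the analytic set
\[
M=\{(x,y)\in C^2:(f(x),f(y))\in F\}
\]
is meager. Fix decreasing dense open sets $O_n\subseteq X^2$ whose intersection is disjoint from $M$, and a complete metric on $X$.

We construct integers $L_n$, nonempty open sets $U_n\subseteq X$ and elements $g_s\in G$ for $s\in T_n$. Start with $U_0=X$ and $g_\emptyset=1_G$. At stage $n$, choose a symmetric open neighborhood $V$ of $1_G$ such that $g_sVg_s^{-1}\subseteq\Delta_{2^{-n}}$ for all $s\in T_n$. For $x\in U_n$, the local orbit $\mathcal O(x,U_n,V)$ is somewhere dense. Its square therefore meets the dense open set
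\[
\{(y,z):(g_s\cdot y,g_t\cdot z)\in O_n\text{ for all }s,t\in T_n\}.
\]
So there are $y\in U_n$, $L_n\ge1$ and $1_G=h_0,h_1,\dots,h_{L_n}$ such that $h_{i+1}h_i^{-1}\in V$, all the points $h_i\cdot y$ lie in $U_n$, and $(y,h_{L_n}\cdot y)$ belongs to the displayed set. Put $g_{s\cat i}=g_sh_i$. By shrinking a small neighborhood of $y$, we find a nonempty open set $U_{n+1}$ such that, for all $s,t\in T_n$ and $i\le L_n$,
\begin{itemize}
\item the closure of $g_{s\cat i}\cdot U_{n+1}$ is contained in $(g_s\cdot U_n)\cap C_n$ and has diameter at most $2^{-n}$,
\item $(g_{s\cat0}\cdot U_{n+1})\times(g_{t\cat L_n}\cdot U_{n+1})\subseteq O_n$.
\end{itemize}

For $a\in Z=\prod_n[L_n]$, let $\varphi(a)$ be the unique point of $\bigcap_ng_{a\rest n}\cdot U_n$. Then $\varphi:Z\to C$ is continuous. If $(a,b)$ is an $m$-edge, then $g_{b\rest n}g_{a\rest n}^{-1}$ is the same element of $\Delta_{2^{-m}}$ for all $n>m$. This element maps $\varphi(a)$ to $\varphi(b)$, so $\varphi$ is short.

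For comeager many pairs $(a,b)$ there are infinitely many $n$ with $a_n=0$ and $b_n=L_n$. For such a pair, $(\varphi(a),\varphi(b))\in\bigcap_nO_n$. Hence the pullback of $F$ under the continuous map $f\circ\varphi$ is meager. It contains $E^{\ell_1}_Z$ by Lemma~\ref{lm:short}. By Lemma~\ref{lm:meager}, $F$ contains a grid.\qed

\section{Proof of Theorem \ref{thm:E3}}

The orbit equivalence relation of a free Borel action is Borel, and so is the map sending a related pair to the group element that relates it. Both facts follow from the Lusin--Souslin theorem.

\begin{proof}[Proof of Theorem~\ref{thm:E3}(1)]
Let $B$ be a separable Banach space. If $B$ contains $c_0$, then $B\cong c_0(\N\times\N)\oplus B'$ by Sobczyk's theorem \cite[Section~2.5]{AK}. So $B$ acts freely by translation on $\R^{\N\times\N}\times B'$. The map $c\mapsto((2^{-k}c(k,n))_{k,n},0)$ reduces $\E_0^\N$ to this action.

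Conversely, let $X$ be a free Polish $B$-space and let $f:2^{\N\times\N}\to X$ be a Borel reduction from $\E_0^\N$ to $E^X_B$. For $(c,c')\in\E_0^\N$, let $\beta(c,c')\in B$ be the vector that moves $f(c)$ to $f(c')$. Then $\beta$ is Borel and $\beta(c,c'')=\beta(c,c')+\beta(c',c'')$.

\medskip\noindent{\bf (I)} \emph{Passing to a bounded cocycle.}
Let $\Gamma=\bigoplus_\N\mathbb Z/2\mathbb Z$, so that $\E_0^\N$ is induced by the Polish group $\Gamma^\N$. Let $H_k\le\Gamma^\N$ be the subgroup acting trivially on the first $k$ rows. These subgroups form a neighborhood base at the identity. We use the local continuity of Borel homomorphisms \cite[Lemma~A.2]{Grebik}. It gives a comeager Borel set $W$ such that for every $c\in W$ there is $k$ with
\[
\|\beta(c,h+c)\|<1\qquad\text{whenever }h\in H_k\text{ and }h+c\in W.
\]
The sets $W_k$ of those $c\in W$ for which $k$ works are co-analytic and increase to $W$. So for some $k$, the set $W_k$ is comeager in a basic open set that depends only on the first $k$ rows. By the Kuratowski--Ulam theorem, we can fix these rows so that $W_k$ is comeager in the space of the remaining rows.

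Identify that space with $2^\N$ by enumerating its coordinates. Then $f$ restricts to a homomorphism from $\E_0$ to $E^X_B$ under which every orbit has a meager preimage. Choose an $\E_0$-invariant dense $G_\delta$ set $C\subseteq2^\N$, contained in $W_k$, on which $f$ and all the maps $c\mapsto\beta(c,\gamma+c)$ for $\gamma\in\Gamma$ are continuous. These maps are bounded in norm by $1$ on $C$.

\medskip\noindent{\bf (II)} \emph{The cocycle oscillates.}
For $t\in2^{<\N}$ let
\[
o(t)=\sup\{\|\beta(c,c')\|:c,c'\in C\cap N_t,\ (c,c')\in\E_0\}.
\]
Suppose that for every $\epsilon>0$, every $t$ has an extension $t'$ with $o(t')\le\epsilon$. Then $o(e\rest n)\to0$ for comeager many $e\in C$. Fix $c\in C$. Given such an $e$, let $c^n\in C$ agree with $e$ below $n$ and with $c$ from $n$ on. The sequence $\beta(c,c^n)$ is Cauchy. Its limit moves $f(c)$ to $\lim_nf(c^n)=f(e)$. So one orbit has a comeager preimage, a contradiction. Thus there are $\epsilon>0$ and $t_0$ such that $o(t)>\epsilon$ for every $t$ extending $t_0$.

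\medskip\noindent{\bf (III)} \emph{A copy of $c_0$.}
Given $t_n$, choose $c_n\in C\cap N_{t_n}$ and $\gamma_n\in\Gamma$ such that $\gamma_n$ vanishes below $|t_n|$ and $v_n=\beta(c_n,\gamma_n+c_n)$ has norm greater than $\epsilon$. Let $t_{n+1}$ be an initial segment of $c_n$, longer than $t_n$, such that
\[
\|\beta(c,\gamma_n+c)-v_n\|<2^{-n}\qquad\text{for all }c\in C\cap N_{t_{n+1}}.
\]
Let $n_1<\dots<n_p$ and $c\in C\cap N_{t_{n_p+1}}$. Add $\gamma_{n_p},\dots,\gamma_{n_1}$ to $c$ in this order. When $\gamma_{n_j}$ is added, the current point still extends $t_{n_j+1}$. Therefore
\[
\Bigl\|\sum_{j}v_{n_j}\Bigr\|\le\Bigl\|\beta\Bigl(c,\ c+\sum_j\gamma_{n_j}\Bigr)\Bigr\|+\sum_j2^{-n_j}\le3 .
\]
So $\sum_nv_n$ is weakly unconditionally Cauchy, while its terms do not tend to $0$. By the Bessaga--Pe\l czy\'nski theorem \cite[Section~2.4]{AK}, $B$ contains $c_0$.
\end{proof}

Ranges of operators of arbitrarily high Borel rank go back to Saint Raymond \cite{SR}. We need the domain to be $\ell_1$, and we give a direct argument.

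\begin{proof}[Proof of Theorem~\ref{thm:E3}(2)]
We may assume that $\alpha\ge3$. Let $I=\N^{<\N}$. For a tree $T\subseteq I$, define a linear map $\Phi_T:\ell_1(I)\to\R^I$ by
\[
\Phi_T(a)_t=a_t-2\sum_{n\,:\,t\cat n\in T}a_{t\cat n}.
\]
The map $(T,a)\mapsto\Phi_T(a)$ is continuous. If $T$ is well-founded, then $\Phi_T$ is injective, by induction on the rank of $t$. If $T$ has a branch $z$, then the kernel contains the vector $u$ with $u_{z\rest k}=2^{1-k}$ for all $k$ and with all other coordinates $0$.

Let $V=\{a\in\ell_1(I):|a_\emptyset|<1\}$. Let $\mathcal W$ be the set of trees $T$ for which there is a $\Sg^0_{\alpha+1}$ set $U\subseteq\R^I$ such that $\Phi_T^{-1}(U)\mathbin{\triangle}V$ is meager. Using a universal set, we see that $\mathcal W$ is analytic. It contains no ill-founded tree. Indeed, for such a tree $\Phi_T^{-1}(U)$ is invariant under translation by $u$, whereas $V$ and $V+u$ are disjoint. The well-founded trees do not form an analytic set, so we can fix a well-founded $T\notin\mathcal W$. Let $\ell_1(I)$ act freely on $\R^I$ by translation through $\Phi_T$, and let $H$ be the range of $\Phi_T$.

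We claim that $H$ is not $\Sg^0_\alpha$. Suppose that it is. By Hjorth's theorem \cite{HjSharp}, an invariant Borel set is open in a finer Polish topology that keeps the action continuous and has a base of sets of the same Borel rank as the given set. In such a topology for $H$, all open sets are $\Sg^0_{\alpha+1}$ in the product topology. The action on the open set $H$ is transitive, so $\Phi_T(V)$ is open in the finer topology by Effros' theorem \cite[Section~3.2]{Gao}. Then $U=\Phi_T(V)$ witnesses that $T\in\mathcal W$, a contradiction.

Now let $\tau$ be any Polish topology on $\R^I$ with the same Borel sets. The identity map from the product topology to $\tau$ is continuous on a dense $G_\delta$ set $C$. By the Kuratowski--Ulam theorem, there is $x$ such that $x+\Phi_T(a)\in C$ for comeager many $a$. Suppose that $x+H$ is $\Sg^0_\alpha$ in $\tau$. Then $C\cap(x+H)$ is $\Sg^0_\alpha$ in the product topology. So is its Vaught transform
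\[
\{y:\exists^*a\ \ y+\Phi_T(a)\in C\cap(x+H)\}=x+H,
\]
by \cite[22.22]{Kechris}. This contradicts the claim.
\end{proof}

The last assertion of Theorem~\ref{thm:E3} follows. The space $\ell_1$ does not contain $c_0$, so none of these actions lies above $\E_0^\N$. In a bounded topology every orbit is $F_\sigma$, because it is a union of countably many translates of a closed set $\overline{\Delta\cdot x}$. So for $\alpha\ge2$ these actions admit no bounded topology.

If one only wants to answer Greb\'ik's question, the following explicit action suffices.

\begin{example}
Let $a\in\ell_1$ act on $\R^\N$ by adding the sequence of tails $(\sum_{k\ge n}a_k)_n$. The action is free, so it does not lie above $\E_0^\N$. Let $\tau$ be a Polish topology with the same Borel sets, and let $C$ be as in the last proof. For a generic $x$, the points $x+q\mathbf 1_{[0,n]}$ and $x+q\mathbf 1_\N$ lie in $C$ for all $n$ and all rational $q\ne0$. The former are obtained from $x$ by vectors of norm $|q|$. They converge in $\tau$ to the latter, which is outside the orbit of $x$. Hence $\tau$ is not bounded.
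\end{example}

\section{Remarks}

The base given by Theorem~\ref{thm:main} is contained in the class $\mathfrak B$ of \cite{Grebik}. Indeed, let $F$ be Borel with $E^{\ell_1}_Z\subseteq F\subseteq E^{c_0}_Z$. Then $F$ is meager and $\liminf_n2^{-n}L_n>0$. Moreover, $F$ contains the $c_0$-equality given by the metrics $|i-j|/(n+1)$ on the sets $[L_n]$. So submeasures are not needed to describe a base.

Some hypothesis on $E$ is necessary in Theorem~\ref{thm:main}. The relation $\E_1$ of eventual equality on $\R^\N$ is not Borel reducible to any action of a Polish group \cite{KL}, so it is not classifiable by countable structures. It contains no grid either, because turbulent actions are generically $\E_1$-ergodic \cite{KR}.

When $E$ is itself a Borel orbit equivalence relation, Theorem~\ref{thm:main} can also be deduced by combining Theorem~\ref{thm:transfer} with Hjorth's dichotomy \cite{HjTurb}. The route through Property (IC) is independent of that dichotomy, describes the invariants explicitly, and allows the ambient orbit equivalence relation to be non-Borel.

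Our theorem bounds the pulled-back relation from both sides but does not identify it. This suggests the following question.

\begin{question}
In Theorem~\ref{thm:main}(2), can $\varphi$ always be chosen so that the pullback of $E$ is Borel reducible to an action of a tsi Polish group?
\end{question}

\end{document}
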